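# NIP expansions of the integers: order, Bohr sets and valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an NIP expansion of $(\mathbb Z,+)$ defines the order, an irrational character, or an infinite family of subgroups, unless every definable family of subsets of $\mathbb Z$ is periodic, with a common period, up to Banach density zero. In finite dp-rank the last alternative holds only for the pure group. We deduce Alouf's trichotomy conjecture for dp-minimal expansions of $(\mathbb Z,+)$ and Walsberg's conjecture on definable group topologies. One ingredient is a sumset theorem for abelian groups of finite dp-rank. It also proves the Eleftheriou–Peterzil conjecture on definably generated abelian groups in o-minimal structures.

## 1. Introduction

Throughout, $\mathcal Z$ is a first-order expansion of $(\mathbb Z,+,0,1)$ and $G$ is a monster model of its theory. Definability allows parameters. The expansion is *proper* if it defines a relation not definable in $(\mathbb Z,+)$. We write $\Sigma_kX$ for the $k$-fold sumset $X+\dots+X$. A subset of $\mathbb Z$ is *syndetic* if finitely many of its translates cover $\mathbb Z$.

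### Previous results

Conant and Pillay [CP], building on Palacín and Sklinos [PS], proved that $(\mathbb Z,+)$ has no proper stable expansion of finite dp-rank. This leaves the problem of describing the unstable ones. Three kinds of dp-minimal examples are known.

- Presburger arithmetic $(\mathbb Z,+,<)$. By Dolich and Goodrick [DG, Corollary 2.20], it has no proper expansion of finite dp-rank.
- The cyclic order $C_\alpha$ pulled back along $n\mapsto n\alpha\in\mathbb R/\mathbb Z$, for irrational $\alpha$ [TW].
- A *generalized valuation*. This is the relation $v(x)\le v(y)$, where $v(x)=\sup\{i:x\in H_i\}$ for a strictly descending chain of subgroups $\mathbb Z=H_0>H_1>\cdots$ [AE, Cl].

The last two kinds have further dp-minimal expansions [W, Cl]. Alouf [A2, Conjecture 1.1] conjectured that every proper dp-minimal expansion defines a structure of exactly one of the three kinds. Walsberg [W, §6] conjectured that every proper dp-minimal expansion eliminating $\exists^\infty$ defines a non-discrete group topology.

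The best results so far are Alouf's, and they concern dp-rank one. A dp-minimal expansion other than Presburger arithmetic eliminates $\exists^\infty$ [A1], and its infinite definable subsets of $\mathbb Z$ are syndetic [A2]. If $G^{00}\ne G^0$, it defines some $C_\alpha$ [A2, Theorem 1.2]. The valuation case remained open. I know of no corresponding classification in higher dp-rank or for NIP expansions.

### New results

An *instance* of a formula $\varphi(x,y)$, with $x$ a single variable, is a set $\varphi(\mathbb Z,b)$ with $b$ a tuple of integers. Consider four properties of $\mathcal Z$.

- **(O)** The order $<$ is definable.
- **(B)** For some irrational $\alpha$, the character $n\mapsto n\alpha\in\mathbb R/\mathbb Z$ is *definable*: the preimages of any two disjoint closed sets are separated by a definable set. Under NIP this is equivalent to $G^{00}\neq G^0$.
- **(V)** Some formula has infinitely many subgroups of $\mathbb Z$ among its instances.
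- **(P)** For every formula there is $n\geq1$ such that each instance differs from a union of cosets of $n\mathbb Z$ by a set of upper Banach density zero.

Each of (O), (B), (V) contradicts (P); for (B) this is Weyl's equidistribution theorem. Under NIP these are the only obstructions.

**Theorem 1.** Every NIP expansion of $(\mathbb Z,+)$ satisfies (O), (B), (V) or (P).

**Theorem 2.** Let $\mathcal Z$ be a proper expansion of $(\mathbb Z,+)$ of finite dp-rank $d$. Exactly one of the following holds.

1. $\mathcal Z$ is interdefinable with $(\mathbb Z,+,<)$.
2. $\mathcal Z$ satisfies (B) or (V).

In the second case $\mathcal Z$ eliminates $\exists^\infty$, and $\Sigma_dX$ is syndetic for every infinite definable $X\subseteq\mathbb Z$.

**Theorem 3 (Alouf's conjecture).** A proper dp-minimal expansion of $(\mathbb Z,+)$ satisfies exactly one of the following: it is interdefinable with $(\mathbb Z,+,<)$; it defines some $C_\alpha$; it defines a generalized valuation. In particular, Walsberg's conjecture holds.

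The proof in [CP] rests on Zilber's indecomposability theorem. We prove a substitute that does not need stability. A *$\bigvee$-definable group* is a small directed union of definable sets on which the group operations are definable.

**Theorem 4.** In an NIP theory, let $\mathcal G$ be an abelian $\bigvee$-definable group whose definable subsets have dp-rank at most $d$, where $d\ge1$. Let $X\subseteq\mathcal G$ be definable and symmetric, with $0\in X$. Then every $\Sigma_kX$ is covered by finitely many translates of $\Sigma_{2d}X$.

In o-minimal structures dp-rank equals dimension. So every definably generated abelian group in an o-minimal structure contains a definable generic set. This was conjectured by Eleftheriou and Peterzil [EP, Conjecture A]; see also the introduction of [BEP]. It was known for subgroups of torsion-free, linear or semialgebraic definable groups, the last under a hypothesis on the ambient structure [BEP]. As recalled in [BEP, §1], it follows that a connected definably generated abelian group is divisible and is a cover of a definable group.

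### Sources of the methods

The link between independence and almost periodicity is familiar from tame dynamics [KL] and NIP arithmetic regularity [CPT]. Lemmas 2.6 and 3.1 are in that spirit. Regularity lemmas give approximations whose complexity grows as the error shrinks, whereas Theorem 1 needs a single formula. Lemma 6.1 uses the known fact that infinite approximate subgroups of $\mathbb Z$ are syndetic [F]. Lemma 6.2 extends dp-minimal arguments from [JSW, A1].

Sections 2–4 prove Theorem 1. Section 5 proves Theorem 4 and uses only Fact 2.3. Sections 6 and 7 prove Theorems 2 and 3.

## 2. Preliminaries

From now on $\mathcal Z$ is NIP. Sets are *uniformly definable* if they are instances of one formula. We use the following published facts.

**Fact 2.1** (see [S, Chapter 6]). Let $\mathcal F$ be a family of measurable sets of VC-dimension $v$ in a probability space. Assume that $\mathcal F$ is countable or that the measure $\nu$ is finitely supported. For $\varepsilon>0$ there is an *$\varepsilon$-sample*: points $p_1,\dots,p_r$ such that
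$$\big|\nu(S)-\tfrac1r|\{i:p_i\in S\}|\big|\le\varepsilon\qquad\text{for all }S\in\mathcal F.$$
The size $r$ depends only on $v$ and $\varepsilon$. For finitely supported $\nu$ the points can be taken in the support. Moreover, $\mathcal F$ has at most $(m+1)^v$ traces on any set of $m$ points.

**Fact 2.2.** Let $\mathcal Z^{\rm Sh}$ be the expansion of $\mathcal Z$ by all externally definable sets.

(a) (Shelah; see [S, Proposition 3.23] and [A2, §2].) Every set definable in $\mathcal Z^{\rm Sh}$ is externally definable in $\mathcal Z$. The structure $\mathcal Z^{\rm Sh}$ is NIP and has the same dp-rank as $\mathcal Z$.

(b) [CS, Corollary 9] If $X$ is externally definable, there is a formula such that every finite $X_0\subseteq X$ satisfies $X_0\subseteq Y\subseteq X$ for some instance $Y$.

(c) [CPS] The group $G^{00}$ is the same for $\mathcal Z$ and $\mathcal Z^{\rm Sh}$. The definable characters are the continuous characters of $G/G^{00}$, so the two structures have the same definable characters.

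**Fact 2.3** ([KOU], [S, Chapter 4]). Suppose $\operatorname{dp}(w/A)\le d$. From any family of sequences mutually indiscernible over $A$, one can remove at most $d$ so that the rest are mutually indiscernible over $Aw$. A structure of dp-rank at most $d$ has no ict-pattern of depth $d+1$ in one variable.

Identify subsets of $\mathbb Z$ with points of $\{0,1\}^{\mathbb Z}$, and let $\sigma$ be the shift, $(\sigma\omega)(x)=\omega(x+1)$. For a formula $\varphi$, let $\Omega=\Omega_\varphi$ be the closure of the set of all translates of instances of $\varphi$ and $\neg\varphi$. It is compact, shift-invariant, closed under complements, and of finite VC-dimension. Its elements are externally definable.

**Lemma 2.4.** Let $\varepsilon>0$. For large $N$, there do not exist finitely supported probability measures $\nu_1,\dots,\nu_N$ on $\mathbb Z$ and reals $\theta_1,\dots,\theta_N$ with the following property: for every $S\subseteq\{1,\dots,N\}$, some $\omega\in\Omega$ satisfies
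$$\nu_i(\omega)\ge\theta_i+\varepsilon\quad(i\in S),\qquad \nu_i(\omega)\le\theta_i-\varepsilon\quad(i\notin S).$$

*Proof.* Take an $\varepsilon/2$-sample of size $r$ for each $\nu_i$. The $2^N$ sets $\omega$ have distinct traces on the union of the samples. Hence $2^N\le(Nr+1)^v$, which bounds $N$. ∎

**Lemma 2.5.** Let $X$ be externally definable. Suppose that, for some $\ell$ and $\theta$, the density of $X$ in $[x,x+\ell)$ is greater than $\theta$ for all sufficiently negative $x$ and less than $\theta$ for all sufficiently positive $x$, or the reverse. Then (O) holds.

*Proof.* The set of $x$ at which this density exceeds $\theta$ is externally definable and differs finitely from a half-line. So $\mathbb N$ is externally definable. By Fact 2.2(b) there are uniformly definable sets $Y_n$ with $[0,n]\subseteq Y_n\subseteq\mathbb N$. Thus the intervals $[0,n]=Y_n\cap(n-Y_n)$ are instances of one formula $\psi$.

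A set $Y$ has the form $[0,n]$ if and only if $Y-Y\ne\mathbb Z$ and $0$ is the unique $y\in Y$ with $y-1\notin Y$. This is a first-order condition. The union of the instances of $\psi$ satisfying it is $\mathbb N$. ∎

For a Borel probability measure $\mu$ on $\Omega$, put $\rho_\mu(t)=\mu\{\omega:\omega(0)\ne\omega(t)\}$.

**Lemma 2.6.** Suppose (B) fails and $\mu$ is $\sigma^n$-invariant for some $n\geq1$. Then $\sup_{t\in k!\mathbb Z}\rho_\mu(t)\to0$ as $k\to\infty$.

*Proof.* The measure $\mu$ is at most $n$ times a $\sigma$-invariant probability measure, so we may assume $n=1$. Write $\rho=\rho_\mu$.

The sets $\{\omega:\omega(s)\ne\omega(t)\}$ form a countable family of finite VC-dimension. Take an $\varepsilon$-sample $\omega_1,\dots,\omega_r$. The values $(\omega_i(t))_{i\le r}$ partition $\mathbb Z$ into finitely many externally definable classes. For $s,t$ in one class and all $x$,
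$$|\rho(x+s)-\rho(x+t)|\le\rho(s-t)\le\varepsilon .$$
Hence $\rho$ is Bohr almost periodic. It also lies in the uniform closure $\mathcal A$ of the finite-valued functions with externally definable fibres.

The space $\mathcal A$ is closed, linear and translation-invariant. If $c_\alpha$ is the Fourier–Bohr coefficient of $\rho$ at $\alpha$, then
$$\frac1L\sum_{0\le j<L}\rho(x+j)e^{-2\pi i\alpha j}\longrightarrow c_\alpha e^{2\pi i\alpha x}$$
uniformly in $x$. So $c_\alpha\neq0$ makes the character $\alpha$ definable in $\mathcal Z^{\rm Sh}$, and hence in $\mathcal Z$. Therefore all frequencies of $\rho$ are rational, and $\rho$ is a uniform limit of periodic functions. Since $\rho(0)=0$, the lemma follows. ∎

## 3. Uniform densities

We show that if (O) and (B) fail, then densities exist uniformly in definable families. Fix $\Omega=\Omega_\varphi$.

### Systems

A *system* is a nonempty closed set $C\subseteq\Omega$ together with a map $\tau=\sigma^n$, $n\ge1$, such that $\tau C=C$. Subsystems use the same $\tau$. For a finite interval $I\subseteq\mathbb Z$, put
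$$A_I(\omega)=\frac1{|I|}\sum_{j\in I}\omega(nj).$$
The *density* of a $\tau$-invariant probability measure $\mu$ is $\mu\{\omega:\omega(0)=1\}$. Let $D(C)$ be the set of densities of such measures on $C$. It is a compact interval whose endpoints are attained by ergodic measures. Inequalities such as $D(C)>a$ apply to all its elements.

The following facts are standard consequences of ergodic decomposition and weak compactness of measures. The letter $J$ denotes an open interval.

**(S1)** If $D(C)\subseteq J$, then $A_I(C)\subseteq J$ for all sufficiently long $I$. Conversely, $D(C)$ lies in the convex hull of $A_I(C)$ for every $I$.

**(S2)** $D(C\cup C')$ is the convex hull of $D(C)\cup D(C')$. For a downward directed family of systems, $D(\bigcap C_i)=\bigcap D(C_i)$.

A *part* of $C$ is a relatively clopen invariant subset. Call $C$ *indecomposable* if its only parts are $\emptyset$ and $C$. The *component* of a point is the intersection of the parts containing it. An ergodic measure is concentrated on one component.

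**(S3)** Directed intersections of indecomposable systems are indecomposable, and components are indecomposable.

Indeed, let $W$ be clopen and suppose $W\cap\bigcap C_i$ is invariant. The clopen set $W\triangle\tau^{-1}W$ misses $\bigcap C_i$, so it misses some $C_i$. Thus every part of $\bigcap C_i$ is the trace of a part of some $C_i$. Both assertions follow.

By compactness and (S2), if a component $K$ has $D(K)\subseteq J$ and misses a given closed set, then some part containing $K$ has the same two properties.

Let $\Lambda^+(\xi)$ and $\Lambda^-(\xi)$ be the sets of limit points of $\tau^j\xi$ as $j\to+\infty$ and $j\to-\infty$.

**(S4)** Both limit sets are indecomposable. Every invariant measure on the orbit closure of $\xi$ is concentrated on their union. If $D(\Lambda^+(\xi))\subseteq J$, then for each sufficiently large $\ell$ we have $A_{[j,j+\ell)}(\xi)\in J$ for all sufficiently large $j$. The analogous statement holds for $\Lambda^-$.

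For the first assertion, suppose $W$ is clopen and $W\cap\Lambda^+(\xi)$ is invariant. The forward orbit eventually avoids $W\triangle\tau^{-1}W$, so it eventually stays inside or outside $W$. The second assertion holds because a nonperiodic orbit has measure zero. The third follows from (S1).

**Lemma 3.1.** Suppose $\xi\in C$ has dense orbit, and let $\varepsilon>0$. There are a nonempty relatively clopen $U\subseteq C$ and an integer $L$ such that
$$|A_I(\omega)-A_I(\omega')|\le\varepsilon\qquad\text{for all }\omega,\omega'\in U\text{ and }|I|\ge L.$$

*Proof.* Suppose not. For each $N$ we construct intervals $I_1,\dots,I_N$, reals $\theta_i$, and a finite $T\subseteq\mathbb Z$, such that the points $\tau^t\xi$ $(t\in T)$ realize all $2^N$ patterns of the inequalities $A_{I_i}\ge\theta_i+\varepsilon/4$ and $A_{I_i}\le\theta_i-\varepsilon/4$. This contradicts Lemma 2.4.

Start with $N=0$ and $T=\{0\}$. Given stage $N$, let $U$ be a relatively clopen neighbourhood of $\xi$ on which every $A_{I_i}\circ\tau^t$, $t\in T$, is constant. By assumption there are $\omega,\omega'\in U$ and $I$ with
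$$|I|\ge\frac4\varepsilon\max_{t\in T}|t|,\qquad A_I(\omega)-A_I(\omega')>\varepsilon.$$
As the orbit is dense, we may take $\omega=\tau^s\xi$ and $\omega'=\tau^{s'}\xi$. Let $I_{N+1}=I$, and let $\theta_{N+1}$ be the midpoint of the two values. Shifting by $t\in T$ changes $A_I$ by at most $\varepsilon/4$. So $(T+s)\cup(T+s')$ works at stage $N+1$. ∎

The next lemma says that, without the order, a passage from low to high density must include a gradual change.

**Lemma 3.2.** Suppose (O) fails. Let $C$ be indecomposable with $D(C)\supseteq[2/3,9/10]$. Then $C$ has an indecomposable subsystem $C'$ such that $D(C')>2/3$ and $D(C')$ is not a singleton.

*Proof.* Put $\beta=9/10$. Suppose instead that

**(H)** every indecomposable subsystem $K$ with $D(K)>2/3$ has a single density.

By (S2), (S3) and Zorn's lemma, we may assume that $C$ is minimal among indecomposable subsystems whose densities include $[2/3,\beta]$. By minimality and (H), every proper indecomposable subsystem $K$ is either

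- *high*: $D(K)=\{\delta\}$ with $\delta\ge\beta$; or
- *low*: $D(K)<\beta$.

For a nonempty relatively clopen $U\subseteq C$, let $C_U$ be the set of points whose orbit avoids $U$. It is a proper closed invariant subset of $C$, possibly empty.

*Step 1. Both limit sets of every $\xi\in C$ are proper subsystems.*

By symmetry, suppose $\Lambda^+(\xi)=C$. Take $U$ and $L$ from Lemma 3.1 with $\varepsilon=1/20$. We claim:

$(\dagger)$ There is $\ell\ge L$ such that, for every sufficiently negative $j$, some $\omega\in U$ has $A_{[j,j+\ell)}(\omega)\ge\beta-\varepsilon$.

Let $\mu$ be an ergodic measure on $C$ of density at least $\beta$. If $\mu(U)>0$, the ergodic theorem and invariance give $\mu\{A_I<\beta-\varepsilon\}<\mu(U)$ for all sufficiently long $I$. This proves $(\dagger)$.

If $\mu(U)=0$, then $\mu$ is concentrated on a component of $C_U$, which is high. Choose a nonempty part $N$ of $C_U$ with $D(N)>\beta-\varepsilon$, and write $N=W\cap C_U$ with $W$ clopen. By compactness there is $k$ such that, for $\omega\in C$,
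$$\tau^j\omega\notin U\text{ for all }|j|\le k\quad\Longrightarrow\quad(\omega\in W\iff\tau\omega\in W).$$
Choose $s_i\to\infty$ such that $\tau^{s_i}\xi$ converges to a point of $N$. Let $t_i>s_i$ be least with $\tau^{t_i}\xi\in U$. Then $t_i-s_i\to\infty$. For large $i$, the orbit avoids $U$ during $[s_i-k,t_i)$, and so it stays in $W$ during $[s_i,t_i-k)$.

A limit point $\omega$ of $(\tau^{t_i}\xi)$ lies in $U$, and $\tau^{-j}\omega\in W\setminus U$ for all $j>k$. Hence $\Lambda^-(\omega)\subseteq N$, and (S4) proves $(\dagger)$.

Now let $I$ be any interval of length $\ell$. Choose a very large $t$ with $\tau^t\xi\in U$. By $(\dagger)$ and the choice of $U$,
$$A_I(\xi)=A_{I-t}(\tau^t\xi)\ge\beta-2\varepsilon=4/5.$$
So $D(C)\ge4/5$, a contradiction.

*Step 2. A category argument.*

The two limit sets of a point $\xi$ are both high or both low. Otherwise (S4) and Lemma 2.5, applied to $\{j:\xi(nj)=1\}$, give (O). So the orbit closure of $\xi$ has all densities at least $\beta$, or all densities less than $\beta$. By (S1), $C$ is the union of the countably many closed invariant sets
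$$\{\omega\in C:A_I(\omega)\ge4/5\text{ whenever }|I|=\ell\},$$
$$\{\omega\in C:A_I(\omega)\le\beta-1/\ell\text{ whenever }|I|=\ell\}.$$
By Baire's theorem one of them, say $F$, contains a nonempty relatively clopen set $U$. Then $C=F\cup C_U$, and either $D(F)>2/3$ or $D(F)<\beta$.

*Step 3. Splitting $C$.*

Every component of $C_U$ is high or low. So for any $a<\beta$, compactness gives a partition $C_U=N\sqcup R$ into parts, possibly empty, with $D(N)>a$ and $D(R)<\beta$.

Suppose $D(F)<\beta$, and take $a=\max D(F)$. Then $N\cap F=\emptyset$. Also $N\ne\emptyset$, since $\beta\in D(C)$. So $C=N\sqcup(F\cup R)$ is decomposable, a contradiction.

Suppose $D(F)>2/3$, and take $a=2/3$. Put $F'=F\cup N$, so that $D(F')>2/3$ and $C=F'\cup R$. Here $R\neq\emptyset$, since $2/3\in D(C)$. An ergodic measure of density at least $\beta$ is concentrated on a component $K$ of $F'$. By (H), $K$ is high, so $K\cap R=\emptyset$. Choose a part $N'$ of $F'$ containing $K$ and missing $R$. Then $C=N'\sqcup((F'\setminus N')\cup R)$ is decomposable, again a contradiction. ∎

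**Proposition 3.3.** If (O) and (B) fail, every indecomposable system has a single density.

*Proof.* Call an indecomposable system *bad* if it has more than one density.

*Claim.* If $(C,\sigma^n)$ is bad and $m=k!$ is large enough, there are bad systems $(C_0,\sigma^m)$ and $(C_1,\sigma^m)$ inside $C$ with $D(C_0)<1/3$ and $D(C_1)>2/3$.

Take $\sigma^n$-invariant measures $\mu,\mu'$ on $C$ with densities $\delta>\delta'$. Put
$$f(\omega)=\limsup_{\ell\to\infty}\frac1\ell\sum_{0\le j<\ell}\omega(mj).$$
By the ergodic theorem, $\int|f(\omega)-\omega(0)|\,d\mu\le\sup_{t\in m\mathbb Z}\rho_\mu(t)$, and likewise for $\mu'$. By Lemma 2.6, for large $k$,
$$\mu\{f>9/10\}+\mu'\{f<1/10\}\ \ge\ \delta+(1-\delta')-o(1)\ >\ 1.\tag{1}$$

If $N$ is a nonempty part of $(C,\sigma^m)$, its finitely many $\sigma^n$-translates cover $C$, by indecomposability. Taking a directed intersection, the same holds for any component of $(C,\sigma^m)$. So there are finitely many components, say $h$, and $\sigma^n$ permutes them transitively. Each has measure $1/h$ under both $\mu$ and $\mu'$.

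By (1), some component $K$ has both $\mu(K\cap\{f>9/10\})>0$ and $\mu'(K\cap\{f<1/10\})>0$. Conditioning on these $\sigma^m$-invariant sets shows that $(K,\sigma^m)$ has $D(K)\supseteq[1/10,9/10]$. Lemma 3.2 gives $C_1$. Applied after complementing all points of $K$, it gives $C_0$. This proves the claim.

Suppose a bad system exists. Apply the claim repeatedly to build a binary tree of bad systems, using one value of $m$ for all the finitely many systems at each level. By (S1), for one large $\ell$ the uniform measure $\nu$ on $\{0,m,\dots,(\ell-1)m\}$ satisfies $\nu(\omega)<1/3$ on all the $0$-children at that level, and $\nu(\omega)>2/3$ on all the $1$-children. These measures contradict Lemma 2.4. ∎

**Corollary 3.4.** Suppose (O) and (B) fail. Then every definable $X\subseteq\mathbb Z$ has a density in every coset $x+n\mathbb Z$. Given $\varphi$, $n$ and $\varepsilon>0$, for all sufficiently large $\ell$ this density is within $\varepsilon$ of
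$$\tfrac1\ell\,|\{0\le j<\ell:x+nj\in X\}|,$$
simultaneously for all instances $X$ of $\varphi$ and all $x$.

*Proof.* Every component of $(\Omega_\varphi,\sigma^n)$ has a single density. So $\Omega_\varphi$ is covered by finitely many parts, each with its densities in an open interval of length $\varepsilon$. Apply (S1) to each. ∎

## 4. Proof of Theorem 1

Assume that (O), (B) and (V) fail. We prove (P).

Corollary 3.4 and Fact 2.1 give the following.

$(*)$ For each $\varphi$ there is $r$ with this property. For every instance $X$ and every $m\ge1$, there are $p_1,\dots,p_r\in m\mathbb Z$ such that, for all $x$, the proportion of $i$ with $x+p_i\in X$ is within $1/5$ of the density of $X$ in $x+m\mathbb Z$.

The essential point is that $r$ does not depend on $m$.

Call a definable set *essentially $n$-periodic* if its density in each coset of $n\mathbb Z$ is $0$ or $1$. By Corollary 3.4, such a set differs from a union of cosets by a set of upper Banach density zero.

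**Lemma 4.1.** For each formula there is $n$ such that every essentially periodic instance is essentially $n$-periodic.

*Proof.* Let $X$ be an essentially $m$-periodic instance, and let $P$ be the union of the cosets of $m\mathbb Z$ in which $X$ has density $1$. By $(*)$, $x\in P$ if and only if $x+p_i\in X$ for a majority of the indices $i$. So these sets $P$ are uniformly definable. So are their stabilizers $\{t:P+t=P\}$, which are nonzero subgroups. As (V) fails, only finitely many stabilizers occur. Let $n\mathbb Z$ be their intersection. ∎

It remains to show that every definable $X$ is essentially periodic. Suppose $X$ is not. For a coset $Q$ of a nonzero subgroup, let $\delta(Q)$ be the density of $X$ in $Q$. Call $Q$ *singular* if $X\cap Q$ is not essentially periodic. Thus $\mathbb Z$ is singular.

*Claim.* There is a singular coset $Q$ such that, for infinitely many $k$, either all singular cosets of $k!\mathbb Z$ inside $Q$ have $\delta\le2/3$, or all have $\delta\ge1/3$.

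Otherwise, for all large $k$, any given singular coset contains singular cosets of $k!\mathbb Z$ with $\delta<1/3$ and with $\delta>2/3$. Build a binary tree of singular cosets, with a common modulus $m_i$ at level $i$. Let $\nu_i$ be uniform on a sufficiently long initial segment of $m_i\mathbb N$. By Corollary 3.4, the translates $X-a$, with $a$ in the leaves of the tree, contradict Lemma 2.4. This proves the claim.

Replacing $X$ by its complement if necessary, assume the first alternative holds for infinitely many $m=k!$. For each such $m$ take $p_1,\dots,p_r\in m\mathbb Z$ from $(*)$, and put
$$Y_m=Q\cap\bigcap_{i=1}^r(X-p_i).$$
Since $2/3+1/5<1$, the set $Y_m$ misses every singular coset of $m\mathbb Z$. On each nonsingular coset it is essentially periodic, because the $p_i$ lie in $m\mathbb Z$. Hence $Y_m$ is essentially periodic. The sets $Y_m$ are uniformly definable, so by Lemma 4.1 they are all essentially $n$-periodic for a single $n$.

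Let $\mu$ be a weak limit of the empirical measures along the orbit of $X$. Then $\rho_\mu(t)$ is the density of $X\triangle(X-t)$. So the density of $(X\cap Q)\triangle Y_m$ is at most
$$r\sup_{t\in m\mathbb Z}\rho_\mu(t),$$
which tends to $0$ by Lemma 2.6. Therefore $X\cap Q$ has density $0$ or $1$ in each coset of $n\mathbb Z$. This contradicts the singularity of $Q$ and proves Theorem 1. ∎

## 5. Sumsets in groups of finite dp-rank

Work in a monster model of an NIP theory. Let $\mathcal G$ be as in Theorem 4, defined over a small set $A$.

**Theorem 5.1.** Let $(\bar a_t)_{t\in\mathbb Q}$ be an $A$-indiscernible sequence of tuples $\bar a_t=(a^1_t,\dots,a^k_t)$ from $\mathcal G$. Let $Y\subseteq\mathcal G$ be $A$-definable, and suppose
$$a^{i_1}_{t_1}+\dots+a^{i_d}_{t_d}\in Y\qquad\text{for all }t_1<\dots<t_d\text{ and all }i_1,\dots,i_d.$$
Then $Y$ contains a coset of the group $\Gamma$ generated by all differences $a^i_s-a^i_t$.

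*Proof.* Intervals are open intervals of $\mathbb Q$, and we identify an interval with the corresponding subsequence. A *word of length $\ell$* in an interval $J$ is an expression
$$\sum_{j=1}^{\ell}\big(a^{i_j}_{s_j}-a^{i_j}_{t_j}\big),\qquad s_j,t_j\in J,\quad s_j\ne t_j.$$
It is *spread* if the pairs $\{s_j,t_j\}$ have pairwise disjoint convex hulls. The *pattern* of a spread word records, from left to right, each $i_j$ and whether $s_j<t_j$.

*Step 1. For every $L$ there are $c_0\in\mathcal G$ and an interval $J$, indiscernible over $Ac_0$, such that $c_0+u\in Y$ for every spread word $u$ in $J$ of length at most $L$.*

Let $n=(d+1)(kL+1)$. Choose intervals $I_1<\dots<I_n$ and points $t_r\in I_r$. Let $i_r\in\{1,\dots,k\}$ be congruent to $r$ modulo $k$, and put $w=\sum_ra^{i_r}_{t_r}$. By Fact 2.3 there is a set $E$ of exactly $d$ indices such that the $I_r$, $r\notin E$, are mutually indiscernible over $Aw$. By hypothesis,
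$$c_0:=\sum_{r\in E}a^{i_r}_{t_r}=w-\sum_{r\notin E}a^{i_r}_{t_r}\in Y.$$
By mutual indiscernibility we may replace each $t_r$ in the last expression by any $s_r\in I_r$. Thus
$$c_0+\sum_{r\notin E}\big(a^{i_r}_{t_r}-a^{i_r}_{s_r}\big)\in Y.\tag{2}$$

There are $kL$ consecutive indices outside $E$. Let $J$ be the convex hull of the corresponding intervals. It is indiscernible over $Ac_0$, since $c_0$ is a sum of terms outside $J$. Taking $s_r=t_r$ deletes a term from (2). So (2) realizes every pattern of length at most $L$ by a word in $J$. Step 1 now follows by indiscernibility.

*Step 2. For every $\ell$ there are $c_0,c\in\mathcal G$ and an interval $J'$ such that, for every spread word $u$ in $J'$ of length at most $\ell$, we have $c_0+c+u\in Y$ and $J'$ is indiscernible over $A\cup\{c_0,c+u\}$.*

Let $\mathcal P$ be the finite set of patterns of length at most $\ell$. Choose $m>d|\mathcal P|$, apply Step 1 with $L=m\ell$, and put $A'=Ac_0$. Choose subintervals $J_1<\dots<J_m$ of $J$. For each $r$ and each $p\in\mathcal P$, fix a word $u_r(p)$ in $J_r$ with pattern $p$.

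For $\bar p\in\mathcal P^m$, put $z(\bar p)=\sum_ru_r(p_r)$. Call $(\bar p,r)$ *exceptional* if $J_r$ is not indiscernible over $A'\cup\{z(\bar p)\}$. By Fact 2.3 there are at most $d|\mathcal P|^m$ exceptional pairs. The cube $\mathcal P^m$ has $m|\mathcal P|^{m-1}$ axis-parallel lines, which is a larger number. So some line, in direction $r$ say, contains no $\bar p$ with $(\bar p,r)$ exceptional.

Let $J'=J_r$, and let $c=\sum_{s\ne r}u_s(p_s)$, where the $p_s$ are the fixed coordinates of this line. Then $J'$ is indiscernible over $A'\cup\{c+u_r(p)\}$ for each $p$. Since $J'$ is also indiscernible over $A'c$, we may replace $u_r(p)$ by any spread word $u$ in $J'$ with the same pattern. Finally, $c+u$ is a spread word in $J$ of length at most $L$, so $c_0+c+u\in Y$.

*Step 3. For every word $u$ in $J'$ of length at most $\ell$, there is a spread word $u'$ in $J'$ of the same length such that $c+u$ and $c+u'$ have the same type over $A'\cup J'$.*

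We use induction on the length; the empty word is spread. Write $u=v+e$, where $e$ is a single difference, and take $v'$ for $v$ by induction. Since $e$ is definable over $A'\cup J'$, the elements $c+u$ and $c+v'+e$ have the same type over this set.

Choose an order automorphism $\pi$ of $J'$ carrying $e$ to a difference $e'$ for which $u'=v'+e'$ is spread. Then
$$\big(c+v'+e,\ (\bar a_t)_{t\in J'}\big)\equiv_{A'}\big(c+u',\ (\bar a_{\pi t})_{t\in J'}\big)\equiv_{A'}\big(c+u',\ (\bar a_t)_{t\in J'}\big).$$
The first equivalence uses indiscernibility over $A'\cup\{c+v'\}$. The second uses indiscernibility over $A'\cup\{c+u'\}$. This proves Step 3.

By Steps 2 and 3, $c_0+c+u\in Y$ for *every* word $u$ in $J'$ of length at most $\ell$. Since $\ell$ was arbitrary, indiscernibility over $A$ shows that every finite subset of $\Gamma$ has a translate inside $Y$. By saturation, so does $\Gamma$. ∎

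**Proof of Theorem 4.** Enlarge $A$ so that $X$ is $A$-definable. If the conclusion fails, $\Sigma_kX$ contains an infinite sequence whose pairwise differences lie outside $\Sigma_{2d}X$. Write each term as a sum of $k$ elements of $X$. By Ramsey's theorem and compactness, there is an $A$-indiscernible sequence $(\bar a_t)_{t\in\mathbb Q}$ in $X^k$ with
$$\sum_i(a^i_0-a^i_1)\notin\Sigma_{2d}X.$$
But Theorem 5.1 applies with $Y=\Sigma_dX$, and gives $\Gamma\subseteq Y-Y=\Sigma_{2d}X$. ∎

## 6. Proof of Theorem 2

In this section $\mathcal Z$ has dp-rank at most $d<\omega$.

**Lemma 6.1.** If $X\subseteq\mathbb Z$ is infinite, symmetric and externally definable, then $\Sigma_{4d}X$ is syndetic.

*Proof.* Put $W=\Sigma_{4d}X=\Sigma_{2d}(X-X)$. Theorem 4, applied in the theory of $\mathcal Z^{\rm Sh}$, gives $W+W\subseteq W+[-R,R]$ for some integer $R$. Fix $w\in W$ with $w>R$. For each $x\in W$ there is then $x'\in W$ with $x<x'\le x+w+R$. Since $W$ is symmetric, it is syndetic. ∎

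### Elimination of $\exists^\infty$

Fix a nonprincipal ultrafilter on $\mathbb N$. "For almost all $(j_0,\dots,j_d)$" means: for almost all $j_0$, for almost all $j_1$, and so on, in that order.

**Lemma 6.2.** Let $Y_j$ be uniformly definable nonempty finite sets with $|Y_j|\to\infty$, and let $W_j=Y_j-Y_j$. Then the symmetric, externally definable set
$$E=\{x:\ x\in W_{j_1}+\dots+W_{j_d}\text{ for almost all }(j_1,\dots,j_d)\}$$
is infinite.

*Proof.* Suppose $E$ is finite. Fix $N\geq1$ and $0\le i\le d$. Given $j_0,\dots,j_{i-1}$, the set $F=\sum_{l<i}W_{j_l}$ is finite. For almost all $j_i$, the set $Y_{j_i}$ has an $N$-element subset $S_i$ with no nonzero difference in $F+E$.

The finitely many integers $a-a'-f$, with $a\ne a'$ in $S_i$ and $f\in F$, lie outside $E$. Every $W_j$ contains $0$, so they also lie outside $\sum_{l>i}W_{j_l}$ for almost all $(j_{i+1},\dots,j_d)$.

We can therefore choose one tuple $(j_0,\dots,j_d)$ and $N$-element sets $S_i\subseteq Y_{j_i}$ such that
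$$(S_i-S_i)\cap\sum_{l\ne i}W_{j_l}=\{0\}\qquad\text{for all }i.$$
For $a_l\in S_l$ and $a\in S_i$, it follows that
$$a_0+\dots+a_d\in a+\sum_{l\ne i}Y_{j_l}\iff a=a_i.$$
The formulas involved do not depend on $N$. Compactness gives an ict-pattern of depth $d+1$, a contradiction. ∎

**Proposition 6.3.** If (P), (V) or (B) holds, then $\mathcal Z$ eliminates $\exists^\infty$.

*Proof.* Suppose there are uniformly definable finite sets of unbounded size. In each case we contradict Lemma 6.2.

*Case (P).* By Lemmas 6.1 and 6.2, $\Sigma_{4d}E$ is syndetic. Each of its finite subsets lies in one of the uniformly definable finite sets $\Sigma_{4d}(W_{j_1}+\dots+W_{j_d})$. Since (P) excludes (O) and (B), Corollary 3.4 applies. It says that these finite sets have uniformly small density in long intervals. This is a contradiction.

*Case (V).* By the Baldwin–Saxl lemma (see [S, Chapter 2]), finite intersections of uniformly definable subgroups are uniformly definable. So there are uniformly definable nonzero subgroups $H_0>H_1>\cdots$. Intersecting sufficiently large finite sets with suitable cosets, we arrange that $|Y_j|\to\infty$ and $W_j\subseteq H_j$. Then $E=\{0\}$.

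*Case (B).* Let $\pi(n)\in(-1/2,1/2]$ represent $n\alpha$. It suffices to arrange that $|Y_j|\to\infty$ and $\max_{w\in W_j}|\pi(w)|\to0$, since then $E=\{0\}$.

Choose a definable $X$ with $\{|\pi|\le1/20\}\subseteq X\subseteq\{|\pi|<1/10\}$. Let $s$ be the supremum of the reals $u$ for which $X\cap\{\pi>u\}$ has positive upper Banach density. Fix $\eta>0$, and choose $c>0$ below the upper Banach density of $X\cap\{\pi>s-\eta\}$.

Let $Y$ be one of our finite sets. Choose a long interval $I$ such that:

- $S=I\cap X\cap\{\pi>s-\eta\}$ has at least $c|I|$ elements;
- each translate of $I$ contains at most $c|I|/10$ elements of $X\cap\{\pi>s+\eta\}$;
- $|y|\le c|I|/20$ for all $y\in Y$.

Let $f(t)$ be the proportion of $x\in S$ with $x+t\in X$. If $f(t)>1/10$, some such $x$ has $\pi(x+t)\le s+\eta$, and so $\pi(t)=\pi(x+t)-\pi(x)<2\eta$. Approximate $f$ by a function $\tilde f$ using a $1/10$-sample from $S$, and put
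$$T=\{t:\tilde f(t)>1/2\text{ and }\tilde f(-t)>1/2\}.$$
The formula defining $T$ is independent of $\eta$ and $Y$. We have $T\subseteq\{|\pi|<2\eta\}$, and $T$ contains every $t$ with $f(t),f(-t)\ge9/10$.

Now take a $c/20$-sample for the uniform measure on $I$ and the sets $(X-y)\triangle(X-y')$. Classify $y\in Y$ by the trace of $X-y$ on this sample. The number of classes is bounded by some $M$ independent of $Y$. For $y,y'$ in one class,
$$|\{x\in S:x+y-y'\notin X\}|\le|I\cap((X-y)\triangle(X-y'))|+|y'|\le c|I|/10.$$
Hence $y-y'\in T$. So some set $Y\cap(y'+T)$ has at least $|Y|/M$ elements, and its differences satisfy $|\pi|<4\eta$. Take $\eta=1/j$ and then $Y$ sufficiently large to obtain $Y_j$. ∎

**Lemma 6.4.** Suppose $\mathcal Z$ eliminates $\exists^\infty$. For each formula there is $N$ such that every instance containing a nonconstant $N$-term arithmetic progression is syndetic.

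*Proof.* Let $\varepsilon=1/(13d)$. Suppose the instance $Y$ contains an $N$-term progression $P$ with step $e\ne0$. Let $f(x)$ be the proportion of $p\in P$ with $x+p\in Y$. Let $\tilde f$ be its approximation by an $\varepsilon$-sample $p_1,\dots,p_r\in P$. Put
$$W=\{t:\ |\tilde f(x+t)-\tilde f(x)|\le3\varepsilon\text{ for all }x\}.$$
This symmetric set is defined by a formula independent of $N$. It contains $je$ whenever $|j|\le\varepsilon N$. So for large $N$ it is infinite, and $\Sigma_{4d}W$ is syndetic by Lemma 6.1.

For $t\in\Sigma_{4d}W$ we have $\tilde f(t)\ge\tilde f(0)-12d\varepsilon>0$, since $\tilde f(0)=1$. Hence $\Sigma_{4d}W\subseteq\bigcup_i(Y-p_i)$, and $Y$ is syndetic. ∎

### The periodic case

**Proposition 6.5.** If $\mathcal Z$ has finite dp-rank and satisfies (P), then it is stable.

*Proof.* Suppose it is unstable. Passing to a reduct, we may assume the language is countable.

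*Generic elements.* Given $\varphi$, choose $n$ by (P), and choose $\ell$ by Corollary 3.4 with $\varepsilon=1/3$. An instance has density $0$ or $1$ in $a+n\mathbb Z$. The density is $1$ exactly when the instance contains a majority of $a,a+n,\dots,a+(\ell-1)n$.

For $\gamma\in\widehat{\mathbb Z}$, the definable sets of density $1$ in the class of $\gamma$ modulo all sufficiently divisible $n$ thus form a complete definable type over $\mathbb Z$. Its global definable extension $p_\gamma$ is given by the same majority tests, so it is finitely satisfiable in $\mathbb Z$. Hence $p_\gamma$ is generically stable. In particular, a definable set containing infinitely many terms of a Morley sequence of $p_\gamma$ belongs to $p_\gamma$ [S, Chapter 2].

Call a definable subset of $G$ *null* if it belongs to no $p_\gamma$. This is a first-order condition on its parameters, and for integer parameters it means density zero. So translates of null sets are null. By Proposition 6.3 and Lemma 6.4, a null set contains no infinite arithmetic progression.

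Call $c\in G$ *generic over $A$* if it lies in no $A$-definable null set. Equivalently, $c$ realizes $p_{\gamma(c)}|A$, where $\gamma(c)\in\widehat{\mathbb Z}$ records the residues of $c$. Theorem 5.1 gives:

$(\ddagger)$ The sum of $d$ distinct terms of a nonconstant $A$-indiscernible sequence in $G$ is generic over $A$.

*A configuration that can always be extended.* By instability there are an element $a\in G$, sequences $I^-$ and $I^+$ of order type $\mathbb Q$, and a formula $\varphi(a,y)$ false on $I^-$ and true on $I^+$, such that the following holds for $A=\emptyset$:

$(\star_A)$ The concatenation $I^-+I^+$ is indiscernible over $A$, and $I^-,I^+$ are mutually indiscernible over $Aa$.

*Claim.* If $A$ is countable and $(\star_A)$ holds, there is $c$ such that:

- $(\star_{Ac})$ holds;
- $c$ is generic over $AI^-I^+$ but not over $AI^-I^+a$;
- $\gamma(c)=k\gamma(a)$ for some $1\le k\le d$.

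Take an $A$-indiscernible sequence $(b_t)_{t\in\mathbb Q}$ with the same Ehrenfeucht–Mostowski type over $A$ as $I^-+I^+$. For each $t$ choose $a_t$ with
$$(a_t,b_{<t},b_{>t})\equiv_A(a,I^-,I^+).$$
By $(\star_A)$, this condition is preserved when an indiscernible sequence is extracted. So we may assume that $(a_t,b_t)_t$ is $A$-indiscernible. The $a_t$ are distinct because of $\varphi$.

The sequence $(a_t)_{0<t<1}$ is indiscernible over $A'=A\,b_{<0}\,b_{>1}$. Fix $0<t_1<\dots<t_d<1$. By $(\ddagger)$ there is a least $k\le d$ such that $c=a_{t_1}+\dots+a_{t_k}$ is generic over $A'$. By minimality and indiscernibility, $c-a_{t_1}$ lies in an $A'$-definable null set. (If $k=1$, this set is $\{0\}$.) So $c$ is not generic over $A'a_{t_1}$.

The sequences $b_{<0}$ and $b_{>1}$ are mutually indiscernible over $Aa_{t_1}c$. Their concatenation is indiscernible over $Ac$, because $c$ realizes over $A'$ a global type invariant over $\mathbb Z$. Finally,
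$$(a_{t_1},b_{<0},b_{>1})\equiv_A(a,I^-,I^+).$$
Moving $c$ by an automorphism over $A$ that witnesses this proves the claim.

*The contradiction.* The condition $(\star_A)$ is preserved under increasing unions. So the claim yields elements $(c_i)_{i<\omega_1}$, where $c_i$ is generic over $I^-I^+c_{<i}$ and lies in a null set $Y_i$ definable over $aI^-I^+c_{<i}$.

Each $Y_i$ uses finitely many parameters. By Fodor's lemma and countability of the language, uncountably many $Y_i$ equal one set $Y$. Infinitely many of the corresponding $c_i$ have the same residue $\gamma$. They form a Morley sequence of $p_\gamma$ inside the null set $Y$, contradicting generic stability. ∎

**Proof of Theorem 2.** If (P) held, $\mathcal Z$ would be stable by Proposition 6.5, and hence not proper by [CP]. So Theorem 1 gives (O), (B) or (V).

If (O) holds, $\mathcal Z$ is interdefinable with Presburger arithmetic by [DG]. If (B) or (V) holds, $\mathcal Z$ eliminates $\exists^\infty$ by Proposition 6.3. Presburger arithmetic does not, so the two cases are exclusive.

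In the second case, let $X\subseteq\mathbb Z$ be infinite and definable. Then $X(G)$ contains a nonconstant indiscernible sequence. By Theorem 5.1, $\Sigma_dX(G)$ contains an infinite arithmetic progression. So $\Sigma_dX$ contains arbitrarily long progressions, and it is syndetic by Lemma 6.4. ∎

## 7. Proof of Theorem 3

Let $\mathcal Z$ be proper, dp-minimal, and not interdefinable with Presburger arithmetic. By Theorem 2, (B) or (V) holds.

If (B) holds, then $G^{00}\ne G^0$, since every continuous character of $G/G^0=\widehat{\mathbb Z}$ has finite order. By [A2, Theorem 1.2], some $C_\alpha$ is definable.

Suppose (V) holds. There is then an infinite definable family $\mathcal H$ of nonzero subgroups. We extract a definable infinite chain.

There is an integer $c\geq1$ such that
$$cH\subseteq K\quad\text{or}\quad cK\subseteq H\qquad\text{for all }H,K\in\mathcal H,\tag{3}$$
where $cH=\{ch:h\in H\}$. Otherwise $[H:H\cap K]$ and $[K:H\cap K]$ can both be arbitrarily large. The cosets $h+K$ $(h\in H)$ and $k+H$ $(k\in K)$ then give an ict-pattern of depth two.

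For a prime $p$, let $v_p(H)$ be the $p$-adic valuation of the index of $H$. The relation $v_p(H)\le v_p(K)$ is definable, since it is equivalent to $H\cap K\not\subseteq pK$.

*Case 1: some $v_p$ is unbounded on $\mathcal H$.* For $K\in\mathcal H$, put
$$K^*=\bigcap\{H\in\mathcal H:v_p(H)\le v_p(K)\}.$$
These groups form a definable chain. Given $K$, choose $L\in\mathcal H$ with $v_p(L)>v_p(K)+v_p(c)$. By (3), every $H$ in the intersection contains $cL$, so $K^*\neq0$. Since $K^*\subseteq K$, the chain is infinite.

*Case 2: every $v_p$ is bounded on $\mathcal H$.* Let $N=\prod_{p\mid c}p^{m_p}$, where $m_p$ is the maximum of $v_p$ on $\mathcal H$. The indices of the groups $H\cap N\mathbb Z$ agree at the primes dividing $c$. By (3), their parts prime to $c$ are linearly ordered by divisibility. So these groups form a definable infinite chain of nonzero subgroups.

In either case, add $\mathbb Z$ to the chain. It has order type $\omega$ under reverse inclusion. The associated generalized valuation is definable: $v(x)\le v(y)$ holds exactly when every member of the chain containing $x$ also contains $y$.

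The three alternatives are exclusive. A cyclic order $C_\alpha$ gives (B), and a generalized valuation gives (V), so Presburger arithmetic defines neither. If both were definable, disjoint $C_\alpha$-arcs and distinct cosets of the valuation subgroups would form an ict-pattern of depth two, because every coset has dense image in $\mathbb R/\mathbb Z$.

Finally, the arcs of $C_\alpha$, or the subgroups of a generalized valuation, give a definable basis for a non-discrete Hausdorff group topology. This proves Walsberg's conjecture. ∎

**Remark.** For dp-rank greater than one, Theorem 2 gives a definable character or a definable family of subgroups. It does not assert that a cyclic order or a chain of subgroups is definable. I also do not know whether $\Sigma_dX$ can be replaced by $X$ in that theorem.
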